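# Uniformization of complete Kähler manifolds with nonnegative bisectional curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every complete Kähler manifold with nonnegative holomorphic bisectional curvature is biholomorphic to a locally symmetric one. Its universal cover is biholomorphic to the product of a compact Hermitian symmetric space and a complex Euclidean space. No strict positivity, curvature bound or volume growth is assumed. We also construct the Kähler–Ricci flow starting from any such metric.

## 0. Results

Write BK for holomorphic bisectional curvature. Ni and Tam [NT] start from a program of Yau which has two parts. A complete noncompact Kähler manifold with BK > 0 should be biholomorphic to $\mathbb C^n$. One with BK ≥ 0 should be a holomorphic vector bundle over a compact Hermitian symmetric space. The flat cylinder shows that the second part must be read on the universal cover.

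**Previous results.**

- Mok [M] classified the compact manifolds with BK ≥ 0.
- Ni–Tam [NT] split the universal cover into a compact factor and a factor with a strictly plurisubharmonic function. They proved Steinness under extra hypotheses.
- With maximal volume growth, the manifold is $\mathbb C^n$. This is due to Chau–Tam [CT] for bounded curvature, and to Liu [L2] and Lee–Tam [LT] in general.
- Datar–Pingali–Seshadri proved that complete noncompact Kähler surfaces of positive sectional curvature are $\mathbb C^2$ [DPS1]. They also proved that BK > 0 forces finite Ricci mass and finite fundamental group [DPS2].
- The paper [DPS2] announces a proof of the BK > 0 conjecture for surfaces. It also reports that OpenAI has announced a claimed proof in all dimensions. I have seen neither argument, use neither, and claim no priority for that case.

We settle the nonnegative part of the program, including the fundamental group.

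**Theorem A.** *Let $(M,g)$ be a complete Kähler manifold with BK ≥ 0. There are a Hermitian symmetric space $Y$ of compact type, possibly a point, and a biholomorphism*
$$\widetilde M\longrightarrow Y\times\mathbb C^m$$
*which turns every holomorphic isometry of $\widetilde M$ into an isometry of the product of the symmetric and Euclidean metrics.*

**Corollary.**

1. *A complex manifold carries a complete Kähler metric with BK ≥ 0 if and only if it is the quotient of some $Y\times\mathbb C^m$ by a freely acting discrete group of holomorphic isometries.*
2. *Such a manifold is diffeomorphic to a vector bundle over a compact locally symmetric space. Its fundamental group is finitely generated and virtually abelian, and it has a continuous plurisubharmonic exhaustion.*
3. *If Ric > 0 at one point, then $M\cong Y\times\mathbb C^m$. If $M$ is noncompact and BK > 0 at one point, then $M\cong\mathbb C^n$.*

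The passage from BK ≥ 0 to BK > 0 rests on the next theorem. Short-time existence was known for bounded curvature [S] and for noncollapsed metrics [LT].

**Theorem B.** *Every complete Kähler metric with BK ≥ 0 is the initial value of a smooth Kähler–Ricci flow of complete metrics with BK ≥ 0. If the universal cover has no compact de Rham factor, the flow exists for all time.*

Section 2 constructs a Lipschitz plurisubharmonic exhaustion. Section 3 constructs the flow, using a maximum principle on holomorphic discs that needs no curvature bound. Sections 5 and 6 extract global coordinates from the flow.

Several ideas come from elsewhere. Lipschitz weights of finite Monge–Ampère mass come from [DPS1, DPS2], and the function field argument goes back to Siegel and Mok. Section 3 is inspired by Poletsky's disc functionals, the convex envelope method of Alvarez–Lasry–Lions, and Ustinovskiy's equation for the inverse metric. The use of Harnack inequalities and charts along the flow follows [CT].

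## 1. Conventions and tools

In Sections 1–6 we assume:

> **(H)** $M^n$ is complete, noncompact, simply connected, de Rham irreducible and nonflat, with BK ≥ 0.

Put $dd^c=i\partial\bar\partial$, $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $S=g^{j\bar k}R_{j\bar k}$. Fix $o\in M$. Let $r=d(o,\cdot)$ and $V(x)=\operatorname{Vol}B(x,1)$. Plurisubharmonic (psh) functions are not identically $-\infty$, and we write
$$u^\delta(x)=\max_{\bar B(x,\delta)}u .$$
Constants $c,C>0$ may change from line to line. We use the following known results.

**(T1)** [NT, Theorems 3.1, 4.1, 4.2]. Let $P_t$ be the heat semigroup, and let $u$ be continuous and psh with $|u|\le Ce^{r^2}$. Then $P_tu$ is psh on a time interval independent of $u$. For small $t$ the kernel of $dd^cP_tu$ is parallel, so under (H) the function $P_tu$ is strictly psh or pluriharmonic. Under (H), harmonic functions of linear growth are constant, and there is a smooth strictly psh function $\phi$ with $|\nabla\phi|\le1$.

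**(T2)** Three circles [L1]. For psh $u$, the function $u^\delta(x)$ is convex in $\log\delta$. The proof for $\log|f|$ uses only plurisubharmonicity and is local to the ball. In particular, psh functions on $M$ that are bounded above are constant.

**(T3)** Hörmander's $L^2$ estimate on complete Kähler manifolds, with singular semipositive weights [D1]. In particular, if a psh weight has $dd^c\ge l\omega$ on a fixed coordinate ball, with $l$ large, one can prescribe the jets of order $cl$ of weighted $L^2$ holomorphic functions at its centre.

**(T4)** Volume doubling, the mean value inequality for nonnegative subharmonic functions, the Cheng–Yau gradient estimate, and Gaussian heat kernel bounds. The last give $|P_tu-u|\le C\sqrt t\operatorname{Lip}u$. We also use $dd^c d(x,\cdot)^2\le C\omega$ in the barrier sense [LW].

**Lemma 1.** *Let $u$ be psh on a Kähler manifold with BK ≥ 0. On an open set of points $x$ with $\bar B(x,2\delta)$ compact, $u^\delta$ is continuous and psh. If also BK ≥ $\kappa>0$ on these balls and $u^\delta-u^{\delta/2}\ge a>0$, then $dd^cu^\delta\ge ca\kappa\,\omega$.*

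*Proof.* Continuity follows from (T2). The maximum defining $u^\delta(x)$ is attained at some $y$ with $d(x,y)=\delta$. Let $\alpha(\zeta)$ be a holomorphic curve through $x$ with unit tangent. Choose a holomorphic curve $\beta(\zeta)$ through $y$ whose tangent is the parallel translate along a minimizing geodesic. The first variation of length vanishes, and the second variation gives
$$d(\alpha(\zeta),\beta(\zeta))\le\delta-c\kappa\delta|\zeta|^2+\operatorname{Re}(q\zeta^2)+O(|\zeta|^3),$$
where we allow $\kappa=0$. We make $q=0$ by the choice of $\beta''(0)$.

By (T2), $u^\delta$ is locally Lipschitz in $\delta$, with slope at least $ca/\delta$ in the second case. Hence
$$u^\delta(\alpha(\zeta))\ge u(\beta(\zeta))+ca\kappa|\zeta|^2-O(|\zeta|^3),$$
with equality at $0$. Average over small circles and use that $u\circ\beta$ is subharmonic. ∎

## 2. A plurisubharmonic exhaustion

Fix small closed concentric geodesic balls $B\Subset B'$ about $o$.

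**Lemma 2.** *There is a Lipschitz psh function $G\ge0$ with $G=0$ on $B$, $\max_{B'}G=1$, and $(dd^cG)^n=0$ outside $B$.*

*Proof.* Normalize $\max_B\phi=0$. Let $E_j$ be the supremum of all psh $w$ with $w\le0$ on $B$ and $w\le\max(1,\phi/j)$ on $M$. Put $a_j=\sup_{B'}E_j$. Since $\phi/j$ is a competitor, $a_j\ge c/j$.

A harmonic barrier gives $E_j\le Ca_j\,d(\cdot,B)$ on $B'$. Thus $E_j$ equals its upper semicontinuous regularization. By Lemma 1, $E_j^\delta-Ca_j\delta$ is a competitor for small $\delta$. So the functions $E_j/a_j$ are uniformly Lipschitz.

The $E_j$ decrease to a bounded psh function, which must be $0$. On any compact set the obstacle is therefore inactive for large $j$, and there $E_j$ is maximal outside $B$. Let $G$ be a subsequential limit of $E_j/a_j$. ∎

For small $t_0$ put $\psi=t_0^{-1}\int_{t_0}^{2t_0}P_tG\,dt$. By (T1) and (T4), $\psi\ge0$ is smooth and
$$|\psi-G|\le C,\qquad|\nabla\psi|\le C,\qquad0<dd^c\psi\le C\omega. \tag{1}$$
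The last bound holds because $\Delta\psi=(P_{2t_0}G-P_{t_0}G)/t_0$.

We do not yet know that $G$ is proper. Nevertheless it satisfies a Bernstein–Walsh inequality.

**Lemma 3.** *We have $w\le G+\sup_Bw$ in each of the following cases:*

*(a) $w$ is psh and $w\le G+C$;*

*(b) $w=k^{-1}\log\sum|f_a|^2$, for finitely many holomorphic functions, or holomorphic $n$-forms, in $L^2(e^{-kG})$.*

*Proof.* Fix a maximal 1-separated set of points $y$. Call $w$ *small* if
$$\sum_yV(y)\Big(A+\sup_{B(y,D)}(w-G)\Big)_+^n<\infty\quad\text{for all }A,D.$$
The functions in (b) are small, by the mean value inequality and doubling.

Suppose the conclusion fails at $x$. By (T3) there is a function $w_0$ of type (b) which is smooth and strictly psh near $x$. Replace $w$ by $(1-\epsilon)w^\delta+\epsilon w_0$ minus a constant, with $\epsilon$ and $\delta$ close to $0$. Now $w$ is small, $w<0$ on $B$, and near $x$ it is strictly psh and exceeds $G$.

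Put $u=\max(w,G)$ and $T=\sum_{i<n}(dd^cu)^i\wedge(dd^cG)^{n-1-i}$. Let $\chi_R$ be a cutoff equal to $1$ on $B(o,R)$, with $|\nabla\chi_R|\le1$. Then
$$\int\chi_R\big((dd^cu)^n-(dd^cG)^n\big)=-\int i\partial\chi_R\wedge\bar\partial(u-G)\wedge T .$$
A ball $B(y,1)$ contributes to the right side only if it meets $\{u>G\}$. It then contributes at most
$$CV(y)\Big(1+\sup_{B(y,3)}(u-G)\Big)^n .$$
This follows from Cauchy–Schwarz and the Chern–Levine–Nirenberg argument. That argument needs only Lipschitz cutoffs: if $h$ is psh, $0\le h\le A$, and $T'$ is closed and positive, then
$$\int\chi^2\,i\partial h\wedge\bar\partial h\wedge T'+A\int\chi^2dd^ch\wedge T'\le CA^2\int i\partial\chi\wedge\bar\partial\chi\wedge T' .$$

By smallness, the right side tends to $0$ as $R\to\infty$. Since $u=G$ near $B$, we get $(dd^cu)^n=0$ outside $B$. This contradicts strict plurisubharmonicity near $x$. ∎

Let $\mathcal R_k$ be the space of holomorphic functions with $|f|^2\le C_fe^{kG}$, and let $\mathcal R=\bigcup_k\mathcal R_k$. By Lemma 3, $\mathcal R_k$ contains all holomorphic functions in $L^2(e^{-kG})$. Its elements satisfy $\sup_{B'}|f|^2\le e^k\sup_B|f|^2$, so the nonzero ones vanish to order at most $Ck$ at $o$. Thus
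$$\dim\mathcal R_k\le C(1+k)^n. \tag{2}$$

Fix a large $k_0$ and functions $F=(F_1,\dots,F_n)$ in $L^2(e^{-k_0G})$ that are coordinates at $o$. Put
$$\Theta=dF_1\wedge\dots\wedge dF_n,\qquad\theta(x)=\max_{\bar B(x,1)}|\Theta| .$$
The gradient estimate gives $|dF|^2\le Ce^{k_0G}$. The function $\log|\Theta|$ is psh.

**Lemma 4.** $V(x)\ge e^{-C(1+G(x))}\theta(x)^{4n}$.

*Proof.* Rescale $F$ so that $|dF|\le1$ on $B(x,4)$. We show $V(x)\ge c\,\theta(x)^{4n}$.

The measure $\mathfrak m=|\Theta|^2dV$ is a constant multiple of the pullback of Lebesgue measure. By the mean value inequality, $\mathfrak m(B(x,2))\ge c\theta^2V$.

For $e\in\mathbb C^n$, the vector field $(dF)^{-1}e$ preserves $\mathfrak m$ and has length at most $C|e|/|\Theta|$. For almost every $y$, the segment $F(y)+[0,1]e$ misses the critical values, which have real codimension at least two. So the trajectory from $y$ exists for unit time unless it leaves $B(x,3)$. The $\mathfrak m$-integral of the lengths of these trajectories, stopped on exit, is at most $C|e|V$.

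Hence, if $|e|\le c\theta^2$, at least half of $B(x,2)$, measured by $\mathfrak m$, stays in $B(x,3)$ for unit time. By Fubini, $F(B(x,3))$ contains half the measure of some Euclidean ball of radius $c\theta^2$. Therefore $c\theta^{4n}\le\mathfrak m(B(x,3))\le CV$. ∎

**Proposition 5.** *We have $\log\theta\ge-C(1+G)$, and $G$ is proper. In particular, $M$ is Stein.*

*Proof.* The second assertion follows from the first. Suppose $x_i\to\infty$ with $G(x_i)$ bounded. Then $\theta(x_i)$ and $V(x_i)$ are bounded below, hence so is $\int_{B(x_i,4)}|F|^2$. This contradicts $F\in L^2(e^{-k_0G})$.

Suppose now that $-\log\theta(x_i)/(1+G(x_i))\to\infty$. Take limits in $i$ along a free ultrafilter.

*Step 1: an order of growth.* Order the elements of $\mathcal R_{k_0+1}$ by the size of $\sup_{B(x_i,1)}|f|$, up to bounded factors. This gives a chain of subspaces, so there is a smallest nonzero element $f_*$. Put
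$$L_i=\max\Big(-\log\theta(x_i),\,-\log\sup_{B(x_i,1)}|f_*|\Big),\qquad v(u)=\lim\frac{u^1(x_i)}{L_i}.$$
For psh $u\le C(1+G)$ we have $v(u)\in[-\infty,0]$. The functional $v$ is subadditive and positively homogeneous.

For every fixed $D$ we have $u^D(x_i)\le o(L_i)$. Applying (T2) and letting $D\to\infty$ gives $v(u^\delta)=v(u)$. Gaussian bounds then give $v(P_tu^1)\le v(u)$. Here $P_tu^1$ is defined because (T2) gives $u^1\ge-C(1+r)^2$.

If $w\le C(1+G)$ is psh and $f\in L^2(e^{-w})$ is holomorphic, the mean value inequality and Lemma 4 give
$$v(\log|f|^2)\le v(w)+4n. \tag{3}$$

Let $\vartheta$ be the infimum of $v(u)$ over psh $u\le G+C$, with $C$ arbitrary. The definition of $L_i$ gives $\vartheta<0$. Also $\vartheta>-\infty$. Indeed, (T3) gives a nonzero $f\in L^2(e^{-k_0\psi-u^1})$. It lies in $\mathcal R_{k_0+1}$, so $-2\le v(\log|f|^2)\le v(u)+4n$.

Choose $u_j$ with $v(u_j)\to\vartheta$ and $\sup_Bu_j=0$. By Lemma 3, $u_j\le G$, so we may assume $u_j\to u$ in $L^1_{\rm loc}$. Then $u_j^1\to u^1$ pointwise, with a uniform quadratic bound. For a small fixed $t$, the smooth psh functions $w_j=P_tu_j^1$ satisfy
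$$w_j\le G+C,\qquad v(w_j)\to\vartheta,\qquad w_j\to P_tu^1\ \text{ in }C^\infty_{\rm loc}.$$

*Step 2: $u$ is not constant.* Otherwise $w_j\to0$. Let $\chi$ be a smooth function equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Fix $A>0$. Solve $\bar\partial\sigma_j=F_1\,\bar\partial\chi(w_j)$ with the weight
$$k_0\psi+Aw_j+\log(1+e^{w_j}).$$
The complex Hessian of the last term controls $\bar\partial\chi(w_j)$. So the squared weighted norm of $\sigma_j$ is at most
$$C_A\int_{\{w_j\le-1\}}|F_1|^2e^{-k_0\psi}\longrightarrow0 .$$
The functions $f_j=\chi(w_j)F_1-\sigma_j$ lie in $\mathcal R_{k_0+A+1}$ and converge to $F_1$. By (3), for large $j$,
$$v(\log|f_j|^2)\le A\vartheta/2+4n .$$
This inequality defines a linear subspace of a finite-dimensional space, so $F_1$ satisfies it too. For large $A$ this contradicts $v(\log|F_1|^2)\ge-2$.

*Step 3: improving the infimum.* A harmonic function with a linear upper bound has linear growth. So (T1) and Step 2 let us choose $t$ with $P_tu^1$ strictly psh. Then $dd^cw_j\ge c\omega$ near $o$ for all large $j$. By (T3), the holomorphic functions in $L^2(e^{-lw_j})$ form a subspace of $\mathcal R_l$ of dimension at least $c_1l^n$ for large $l$. The constant $c_1$ is independent of $j$.

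By (2), for a small fixed $\epsilon>0$ there are arbitrarily large $l$ with
$$\dim\mathcal R_l-\dim\mathcal R_{(1-\epsilon)l}<c_1l^n .$$
Otherwise, summing a geometric series would violate (2). For such $l$ there is a nonzero $f\in\mathcal R_{(1-\epsilon)l}\cap L^2(e^{-lw_j})$, and
$$(1-\epsilon)l\vartheta\le v(\log|f|^2)\le l\,v(w_j)+4n .$$
Letting $j\to\infty$ gives $\epsilon l|\vartheta|\le4n$. This is false for large $l$. ∎

## 3. The flow

For a solution of $\partial_t\omega=-\operatorname{Ric}$, define a function on $T^*M$ by $N(\xi,t)=|\xi|^2_{g(t)}$. Recall that BK ≥ 0 is equivalent to plurisubharmonicity of $\log N$. We write $N_0$ for the function belonging to $g$.

**Proposition 6.** *Under (H) there is a smooth Kähler–Ricci flow of complete metrics $g(t)$, $t\ge0$, with $g(0)=g$ and the following properties.*

*(a) The function $\log N(\xi,|\tau|^2)$ is psh on $T^*M\times\mathbb C$.*

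*(b) Holomorphic isometries of $g$ preserve $g(t)$.*

*(c) $\log|\Theta|^2_{g(t)}\le C(1+t+\psi)$.*

*(d) For each $t$ there is a function $r_t$, 1-Lipschitz for $g(t)$, with $|r_t-r|^2\le Ct\,(1+tS(\cdot,t))$.*

Property (a) contains both preservation of BK ≥ 0 and Cao's Harnack inequality [Ca].

### 3.1. Approximating flows

Fix a smooth convex function $\chi$ on $(-\infty,0)$ which vanishes on $(-\infty,-2]$ and equals $-\log(-s)$ near $0$. For regular values $j\to\infty$ of $\psi$, put
$$\Omega_j=\{\psi<j\},\qquad\chi_j=\chi(\psi-j),\qquad\omega_j=\omega+dd^c\chi_j .$$
By (1), we have $\omega\le\omega_j\le Ce^{2\chi_j}\omega$ and $|\nabla\chi_j|_{g_j}\le C$, uniformly in $j$.

The metric $g_j$ is complete and has bounded geometry of all orders in Cheng–Yau's charts. It satisfies $\operatorname{Ric}(\omega_j)=-(n+1)\omega_j+O_j(\omega)$ [CY, §1]. So for each $T$ there is an $A$ such that $\omega_j-T\operatorname{Ric}(\omega_j)+A\,dd^c\psi$ is uniformly equivalent to $\omega_j$. By [LZ, Theorem 4.1], the flow $g_j(t)$ exists for all time. On finite time intervals it is equivalent to $g_j$ and has bounded derivatives of all orders.

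Let $\mathcal T_t$ be the solution operator of the heat equation along $g_j(t)$. It does not increase Lipschitz constants. Put
$$U=\int_0^tS\,ds=\log\frac{\omega_j^n}{\omega_j(t)^n},\qquad Q=\int_0^t(sS+n)\,ds=tU-\int_0^tU\,ds+nt .$$
Since $S\ge-n/t$, we have $Q\ge0$. Also $dd^cQ=t\operatorname{Ric}+\omega_j(t)-\omega_j$, so
$$(\partial_t-\Delta)Q=\operatorname{tr}_{\omega_j(t)}\omega_j .$$
Thus $d_g(x,\cdot)^2+CQ$ and $\chi_j+Q$ are supersolutions. Consequently, for every $g$-Lipschitz function $h$,
$$|\mathcal T_th-h|\le C\operatorname{Lip}(h)\sqrt Q,\qquad\mathcal T_t\chi_j\le\chi_j+Q. \tag{4}$$

For $f_1,\dots,f_p\in\mathcal R$, the function $\log|df_1\wedge\dots\wedge df_p|^2_{g_j(t)}$ is a subsolution. Hence
$$\log|df_1\wedge\dots\wedge df_p|^2_{g_j(t)}\le C(1+\mathcal T_t\psi). \tag{5}$$

We now obtain bounds independent of $j$ on compact subsets of $M\times[0,\infty)$. Pseudolocality [CTY] and [Ch, Theorem 3.1] bound the curvature on a compact set for a uniform short time. With $S\ge-n/t$, this gives $U\ge-C$ and $Q\le C(1+U_+)$ on finite time intervals.

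Elements of $\mathcal R$ give coordinates at every point. So (4) and (5) with $p=n$ give $U\le C+C\sqrt{1+U_+}$. Hence $U$ and $Q$ are locally bounded. Then (5) with $p=1$ bounds $g_j(t)$ below, and the determinant bound bounds it above.

By [SW] and Shi's local estimates, a subsequence converges smoothly to a flow $g(t)$ on $M\times[0,\infty)$ with $g(0)=g$.

### 3.2. An algebraic inequality

Let $\Pi=\sum\partial_{z_j}\wedge\partial_{\xi_j}$ be the holomorphic Poisson bivector of $T^*M$. For a Hermitian form $H$ on a tangent space of $T^*M$, put
$$q(H)=\langle\Pi,\Pi\rangle_{\Lambda^2H}=\sum_{j,k}\big[H(\partial_{z_j},\partial_{z_k})H(\partial_{\xi_j},\partial_{\xi_k})-H(\partial_{z_j},\partial_{\xi_k})H(\partial_{\xi_j},\partial_{z_k})\big].$$

In Kähler normal coordinates, $dd^cN=R_\xi\oplus I$, where $R_\xi$ is the curvature tensor contracted with $\xi$ and $\bar\xi$. Along a flow, $\operatorname{tr}R_\xi=\partial_tN$. Put $\rho=\partial_t\log N$; this is the Ricci curvature in the direction of $\xi$.

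Let $\Gamma$ be a function on the base and $b=\log N+\Gamma$. Substitution in the formula for $q$ gives
$$N\,q\big(dd^cb+|\partial b|^2\big)\le\rho+\Delta\Gamma+|\partial\Gamma|^2. \tag{6}$$
The omitted term is $-|\langle\partial\Gamma,\xi\rangle|^2/N$.

**Lemma 7.** *If $H\ge0$ and $H\ge R\oplus I$, where $R$ is any Hermitian form, then $q(H)\ge\operatorname{tr}R$.*

*Proof.* Let $E(x)=\min_\eta H((x,\eta),(x,\eta))$ be the Schur complement. Then $E\ge0$, $E\ge R$, and $H'=H-E\oplus0\ge0$. The vertical block $D$ of $H$ satisfies $D\ge I$. So
$$q(H)=q(H')+\operatorname{tr}(ED^{\mathsf T})\ge\operatorname{tr}E\ge\operatorname{tr}R .\qquad∎$$

### 3.3. A maximum principle on discs

Fix $T$. Let $g'(t)$, on a domain $\Omega'$, be one of the flows $g_i(t)$ or its pullback by a holomorphic isometry of $g$. Let $K$ bound its Ricci curvature on $[0,T]$.

For $j$ large put $\varphi_t=\mathcal T_t(\psi+\chi_j)$. Then $|\partial\varphi_t|\le L$, with $L$ independent of $j$. For $a\in[0,1]$ define
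$$\Gamma=\epsilon e^{At}(1+\varphi_{at}^2),\qquad A=K+6L^2,\qquad\epsilon e^{AT}\le1 .$$
With respect to $g_j(at)$ we have
$$\partial_t\Gamma-K\Gamma\ge a(\Delta\Gamma+|\partial\Gamma|^2). \tag{7}$$
Given $\epsilon$, take $j$ so large that $\log N_j+\Gamma\ge\log N_0$ at $t=0$. This is possible because $g_j=g$ on $\{\psi\le j-2\}$ and $g_j\le Ce^{2\chi_j}g$.

All discs below are holomorphic in the unit disc and smooth on its closure. The symbol $\oint$ denotes the mean over the unit circle. Fix a scalar disc $\tau$ with $|\tau|\le1$, and put $a(\zeta)=|\tau(\zeta)|^2$.

Consider discs $\gamma$ in $T^*M$ whose boundary values are nonzero covectors over $\Omega_j$, and whose centre is a nonzero covector over $\Omega'$. Define
$$\mathcal J(\gamma,t)=\log N'(\gamma(0),a(0)t)-\oint\big(\log N_j(\gamma,at)+\Gamma\big).$$

**Lemma 8.** *$\mathcal J\le0$ for $0\le t\le T$.*

*Proof.* Constants here may depend on $j$, $\epsilon$, $T$ and $g'$. Since $\log N_0$ is psh, $\mathcal J(\cdot,0)\le0$.

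*Step 1: almost maximizing discs.* Multiplying the covector by a nowhere vanishing holomorphic function does not change $\mathcal J$. So normalize $N_0(\gamma)=1$ on the circle. Then $\gamma$ lies in the compact set $\{\psi\le j,\ N_0\le1\}$. Since $\varphi_t-\varphi_0$ is bounded,
$$\mathcal J\le\log N'(\gamma(0),0)+C+\oint\big(C\varphi_0-\tfrac\epsilon2\varphi_0^2\big). \tag{8}$$
In particular, $\mathcal J$ is bounded above.

Suppose $\sup e^{-(K+1)t}\mathcal J>0$, and take a maximizing sequence $(\gamma,t)$. The symbol $o(1)$ refers to this sequence. By (8), $\oint\varphi_0^2\le C$. Also the centres stay in a compact set of nonzero covectors over $\Omega'$, because $N'/N_0\to0$ at $\partial\Omega'$.

The first two time derivatives of $\mathcal J$ are bounded along the sequence. So $t$ stays away from $0$, and
$$\partial_t\mathcal J\ge(K+1)\mathcal J-o(1). \tag{9}$$

*Step 2: second variation.* Embed the Stein manifold $T^*M$ in a Euclidean space, and let $\pi$ be a holomorphic retraction from a neighbourhood. On the circle put $\delta=(j-\psi(\gamma))/j$. Then $\oint\log^2\delta\le C$.

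By bounded geometry, the ambient derivatives of $b=\log N_j+\Gamma$ up to order three are bounded by a fixed power of $1/\delta$. Fix a large $p$ and put $|W|_*=\delta^{-p}|W|$.

Let $W$ be a holomorphic vector field along $\gamma$ with $|W|_*\le1$ on the circle. The discs $\pi(\gamma+sW)$ are admissible for complex $|s|\le c$, and $\mathcal J$ is uniformly $C^3$ in $s$. Almost maximality gives $\partial_s\mathcal J=o(1)$ and $\partial_s\partial_{\bar s}\mathcal J\le o(1)$.

Put $H=dd^cb+|\partial b|^2$ on the circle, and $H_0=dd^cN'/N'$ at the centre. The two variation formulas and Cauchy–Schwarz give
$$H_0(W(0))\le\oint H(W)+o(1)\sup_{|\zeta|=1}|W|_*^2 \tag{10}$$
for all holomorphic $W$. The form $H$ is bounded with respect to $|\cdot|_*$.

*Step 3: factorization.* We use Wiener–Hopf factorization in the following form: for any smooth positive Hermitian form along the circle, there is a holomorphic frame over the disc that is unitary on the circle.

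Apply this first to $|\cdot|_*$. In such a frame, a measurable field of length at most $1$ is an almost everywhere limit of trigonometric polynomials of length at most $1$. Multiplication by a high power of $\zeta$ makes these holomorphic and zero at the centre, without changing $H(W)$. So (10) shows that the negative part of $H$ satisfies $\oint|H_-|_*\to0$.

Let $\eta\to0$ slowly. Choose a smooth form $H^\sharp$ with
$$H_++\eta|\cdot|_*^2\le H^\sharp\le H_++2\eta|\cdot|_*^2 .$$
Take a holomorphic frame that is unitary for $H^\sharp$ on the circle, and let $H_1$ be the form at the centre for which it is unitary. By (10), $H_0\le(1+o(1))H_1$. The coefficients of $\Pi$ in this frame are holomorphic, so
$$\log q(H_1)\le\oint\log q(H^\sharp).$$
Lemma 7 gives $\rho'/N'\le(1+o(1))\,q(H_1)$ at the centre. Put
$$\Lambda=\log N'-\oint\log N_j=\mathcal J+\oint\Gamma\ \ge\ 0 .$$
Since $\log a$ is subharmonic, we obtain
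$$e^{-\Lambda}a(0)\rho'\le(1+o(1))\exp\oint\log\big(aN_jq(H^\sharp)\big). \tag{11}$$

*Step 4: the time derivative.* On the circle put $y=a\rho_j+\partial_t\Gamma-K\Gamma$. Then $y\ge-C$ and $\oint y\le C$. By (6) and (7),
$$0\le aN_jq(H^\sharp)\le y+e,\qquad e=C\delta^{-p'}(\eta+|H_-|_*),$$
for a fixed $p'$.

The error $e$ tends to $0$ in measure. Hence $\oint y_-\to0$. Since $\log(1/\delta)$ is bounded in $L^2$, we also have $\oint\log(1+e/\kappa)\to0$ for each $\kappa>0$. Now use $y+e\le(y_++\kappa)(1+e/\kappa)$ and Jensen's inequality, and let $\kappa\to0$. The right side of (11) is therefore at most $\oint y+o(1)$. It follows that
$$\partial_t\mathcal J=a(0)\rho'-\oint y-K\oint\Gamma\le K(1-e^{-\Lambda})-K\oint\Gamma+o(1)\le K\mathcal J+o(1).$$
This contradicts (9). ∎

### 3.4. Proof of Proposition 6

By (4), $\varphi_t$ is locally bounded independently of $j$. In Lemma 8, let $j\to\infty$ and then $\epsilon\to0$. This gives
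$$\log N'(\gamma(0),t|\tau(0)|^2)\le\oint\log N(\gamma,t|\tau|^2).$$
Taking $g'=g_i$ and letting $i\to\infty$ proves (a). Taking constant discs and $g'=\kappa^*g_i$, for a holomorphic isometry $\kappa$, gives $\kappa^*N\le N$. The same holds for $\kappa^{-1}$, which proves (b).

By (a), BK ≥ 0, the metrics decrease, and $tS(x,t)$ increases in $t$. So
$$Q\le t(U+n),\qquad Q\le t(tS+n).$$
Let $r_t$ and $\psi_t$ be subsequential limits of $\mathcal T_tr$ and $\mathcal T_t\psi$. Then (4) gives (d). The function $\psi_t\ge\psi$ is proper and Lipschitz for $g(t)$, so $g(t)$ is complete.

By Proposition 5 and (5), each closed unit ball of $g$ contains a point where
$$U=\log|\Theta|^2_{g(t)}-\log|\Theta|_g^2\le C(1+\psi_t).$$
At that point (4) gives $\psi_t\le\psi+C\sqrt{t(1+\psi_t)}$, hence $\psi_t\le2\psi+C(1+t)$. Both functions are uniformly Lipschitz for $g$, so this holds everywhere. Now (5) gives (c). ∎

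## 4. Reduction to positive curvature

**Proposition 9.** *Under (H), the group $\mathcal I$ of holomorphic isometries is compact, and there is a biholomorphism $M\to\mathbb C^n$ that conjugates $\mathcal I$ into $U(n)$.*

The proof occupies Sections 4–6.

For small $t>0$, the metric $g(t)$ is still irreducible and nonflat. It is not Ricci-flat, since BK ≥ 0. It is not symmetric, since it is noncompact with Ric ≥ 0. By Berger's theorem its holonomy is $U(n)$.

We claim that BK > 0, following Gu [G]. On the bundle of pairs $(X,Z)$, with Uhlenbeck's identification, $u=R(X,\bar X,Z,\bar Z)$ solves a horizontal heat equation with a reaction term. Mok's second variation inequality [M] bounds that term below, locally, by $-C$ times the size of the negative part of the Hessian of $u$ in $(X,Z)$. The local strong maximum principle of [BS] then makes the zero set of $u$ invariant under parallel transport. If this set contained a pair of nonzero vectors, averaging over $U(n)$ would give $S\equiv0$. This proves the claim.

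By Proposition 6(b) we may replace $g$ by $g(t)$. **From now on BK > 0.** The objects of Sections 2 and 3 are those of this new metric.

Choose $k$ with $\log|\Theta|^2\le(k-1)G+C$. For every $L$, the function $\max(\log|\Theta|^2,kG-L)$ equals $kG-L$ outside a compact set. Stokes' theorem and $L\to\infty$ give
$$\int\operatorname{Ric}^n\le k^n\int(dd^cG)^n<\infty,$$
which recovers a theorem of [DPS2]. Since $\operatorname{Ric}^n$ is positive and $\mathcal I$-invariant, the orbits of $\mathcal I$ are bounded. So $\mathcal I$ is compact.

## 5. Large charts

Put
$$\lambda(t)=tS(o,t),\qquad\mu(t)=\int_0^tS(o,s)\,ds .$$
By Proposition 6(a), $\log N(\xi,t)$ is convex in $\log t$. Hence $g(t)\to0$ locally uniformly, $\lambda$ increases, and $\mu\ge c\log t$. By Proposition 6(c), $\mu\le C(1+t)$. Thus $\lambda(t)\le\mu(et)\le Ct$ for $t\ge1$.

Taking determinants in Proposition 6(a) gives $|\partial(tS)|^2\le tS\,\partial_t(tS)$. Integration along a path gives
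$$tS(x,t)\le\lambda(t')\exp\frac{C\,d_t(x,o)^2}{t'-t}\qquad(t<t'). \tag{12}$$

Suppose $S(\cdot,t)\le C\ell^{-2}$ on $B_t(o,\ell)$, where $\ell^2\le Ct$. Since BK ≥ 0 and $tS$ increases, the full curvature is bounded by $C\ell^{-2}$ on a backward parabolic neighbourhood. Shi's estimates bound its derivatives. By [TY, Proposition 1.2] there is then a holomorphic immersion $\Phi$ of the unit ball $\mathbb B$, with $\Phi(0)=o$ and $\Phi^*g(t)$ uniformly equivalent to $\ell^2g_{\rm euc}$. It can be taken injective if the injectivity radius at $o$ is at least $c\ell$.

By (12) with $t'=2t$, such immersions exist with $\ell=1$ for all $t\ge1$.

The next lemma says that every direction contracts at a rate comparable to the total rate.

**Lemma 10.** *There are $b\in(0,1)$ and a ball $B_0$ about $o$ such that $g(t)\le e^{-2b\mu(t)}g$ on $B_0$ for large $t$.*

*Proof.* Use the immersion with $\ell=1$, and equip $\mathbb B$ with $\Phi^*g\ge c\,g_{\rm euc}$. For a small fixed $\delta$, the ball $B_g(o,2\delta)$ lifts into $\frac12\mathbb B$, and Lemma 1 applies on $\frac12\mathbb B$ to $u=\log|z_i|$.

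Since $z_i(o)=0$, Montel's theorem and the maximum principle give $u^\delta-u^{\delta/2}\ge c$ on $B_g(o,\delta/4)$, uniformly in $t$. So $u^\delta\le0$ is psh, and $dd^cu^\delta\ge c\omega$ on that ball.

Apply Hörmander's estimate on $\frac12\mathbb B$, with weight $Au^\delta$ plus a cut-off logarithmic pole at $o$. Here $A$ is large and independent of $t$. We obtain a holomorphic $n$-form $s$ with $|s(o)|_g=1$ and
$$\int|s|^2\le\int|s|^2e^{-Au^\delta}\le C\exp\big(-Au^{\delta/2}(o)\big).$$
The Euclidean mean value inequality bounds the left side below by $c|s(o)|^2_{g(t)}=ce^{\mu}$. Thus $|z_i|\le Ce^{-\mu/A}$ on $B_g(o,\delta/2)$. Cauchy's estimates finish the proof. ∎

**Lemma 11.** *There are times $t_k\to\infty$ such that, with $\ell^2=t_k/\lambda(t_k)\ge c$, the metric $g(t_k)$ has injectivity radius at least $c\ell$ at $o$, and*
$$c\ell^{-2}g(t_k)\le\operatorname{Ric}\le C\ell^{-2}g(t_k)\quad\text{on }B_{t_k}(o,c\ell).$$

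*Proof.* Define $t_k$ by $\mu(t_k)=b^{-k}$. For a $g$-unit covector $\xi$ at $o$,
$$\log N(\xi,t_k)\ge2b\mu(t_k),\qquad\log N(\xi,t_{k-1})\le\mu(t_{k-1})=b\mu(t_k).$$
By convexity, at $(o,t_k)$ every eigenvalue of $t_k\operatorname{Ric}$ is at least
$$\frac{b\mu(t_k)}{\log(t_k/t_{k-1})}\ge b\lambda(t_{k-1}).$$

Infinitely many $k$ satisfy $\lambda(t_{k+2})\le b^{-6}\lambda(t_{k-1})$. Otherwise $\lambda(t_k)\ge cb^{-2k}$, and the numbers $\log(t_{k+1}/t_k)\le\mu(t_{k+1})/\lambda(t_k)$ would be summable. Consider only such $k$. For large $k$ we have $t_{k+2}-t_{k+1}\ge\ell^2$, so (12) gives
$$S(\cdot,t)\le C\ell^{-2}\quad\text{on }B_t(o,\ell),\qquad t_k\le t\le t_{k+1}. \tag{13}$$
Shi's estimates now give the Ricci bounds.

Let $\gamma$ be a loop at $o$ of $g(t_k)$-length at most $c\ell$, with $c$ small. We claim that at every later time its length is a small fraction of the curvature scale at $o$. Up to time $t_{k+1}$ this follows from (13). If $\lambda$ is bounded, (13) holds for all $t\ge t_k$.

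If $\lambda\to\infty$, then $\log t=o(\mu)$. Convexity and the lower Ricci bound give $g(t)\le(t_k/t)^{c\lambda(t_k)}g(t_k)$ along $\gamma$. So from time $t_{k+1}$ on, the length is at most $\ell e^{-c\mu(t_k)}=o(1)$, and the curvature bound at scale $1$ proves the claim.

Hence $\gamma$ lifts under $\exp_o^{g(t)}$ for every $t\ge t_k$. The set of times at which the lift closes up is open and closed. It contains all large $t$, because $M$ is simply connected and a fixed null-homotopy becomes arbitrarily short. So the lift closes up at $t_k$, which gives the injectivity radius bound. ∎

## 6. Global coordinates

From now on $t=t_k$ and $\mu=\mu(t_k)$. Limits and $o(\cdot)$ are taken along a free ultrafilter on the times of Lemma 11.

### 6.1. Algebraic charts

Let $\mathbb K$ be the fraction field of $\mathcal R$. Counting monomials $F^\alpha h^i$ against (2) shows that every $h\in\mathcal R$ is algebraic over $\mathbb C(F)$, of uniformly bounded degree. So $\mathbb K$ is a finite extension of $\mathbb C(F)$.

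Fix a nonzero holomorphic section $\sigma_*$ of $K_M^{-1}$ in $L^2(e^{-k_0\psi})$.

By Lemma 11 and (T3), for a fixed large $m$ we can prescribe 1-jets at $o$ of sections of $K_M^{-m}$ that are $L^2$ for $g(t)$, with uniform bounds in the rescaled chart. This gives sections $\sigma_0,\dots,\sigma_n$, depending on $k$, such that
$$z=(\sigma_1/\sigma_0,\dots,\sigma_n/\sigma_0):U_k\longrightarrow\mathbb B$$
is a chart centred at $o$. On $U_k$ we have $\sigma_0\ne0$, and $g(t)$ is uniformly equivalent to $\ell^2g_{\rm euc}$. Every compact set lies in $U_k$ for large $k$. Proposition 6(d) and Lemma 10 give
$$U_k\subset B_g\big(o,C\sqrt{t\lambda}\big),\qquad|z|\le e^{-c\mu}\ \text{ on }B_0. \tag{14}$$

By Proposition 6(c), the $n$-forms $\sigma_i\Theta^{m+1}$ lie in $L^2(e^{-CG})$, with $C$ independent of $k$. By Lemma 3, the functions $\sigma_*\sigma_i\Theta^{m+1}$ lie in one fixed $\mathcal R_l$. So all the $\sigma_i$ lie in one finite-dimensional space $\mathcal E$, and quotients of elements of $\mathcal E$ belong to $\mathbb K$.

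After normalization in $\mathcal E$, the sections $\sigma_0$ converge to some $\sigma_\infty\ne0$. By Hurwitz's theorem, $\sigma_\infty$ vanishes nowhere. Put
$$\mathcal V=\{\sigma/\sigma_\infty:\ \sigma\in\mathcal E,\ \sigma(o)=0\}\subset\mathcal O(M)\cap\mathbb K .$$

Write $\|h\|_k=\sup_{|z|\le1/2}|h|$. Say that a sequence in $\mathbb K$ has *bounded degree* if its terms are quotients of elements of one finite-dimensional subspace.

**Lemma 12.** *If $h_k\ne0$ has bounded degree and is holomorphic on $U_k$, then for a fixed $p$,*
$$\sup_{|z|\le3/4}|h_k|\le C\max_{|\alpha|\le p}|\partial_z^\alpha h_k(0)|\le C\|h_k\|_k .$$
*In particular, $h_k/\|h_k\|_k$ converges on $\{|z|<3/4\}$ to a nonzero holomorphic function.*

*Proof.* By (2), $h_k$ and $z$ satisfy an irreducible polynomial relation of bounded degree $p$. On a generic line through $0$, the function $h_k$ is therefore constant or at most $p$-valent. Cartwright's theorem [H, Chapter 2] bounds a $p$-valent function on a smaller disc by its first $p+1$ Taylor coefficients. ∎

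For $h\in\mathcal O(M)\cap\mathbb K$, $h\ne0$, define
$$\deg h=\lim\mu^{-1}\log\|h\|_k .$$
This is nonnegative, and it is finite by Lemma 12. Indeed, $z$ is bounded on $B_0$ and has Jacobian at least $e^{-C\mu}$ at $o$ in fixed coordinates, so the $p$-jet of its inverse is at most $e^{C\mu}$.

Lemma 12 also shows that $\deg$ is additive on products. So $-\deg$ extends to a valuation of $\mathbb K$. Given finitely many nonzero $h\in\mathbb K$, a generic point $z_*$ with $|z_*|<1/4$ has a fixed neighbourhood on which
$$|h|=e^{(\deg h+o(1))\mu},\qquad|\partial_z\log h|\le C. \tag{15}$$

By (14) and the Schwarz lemma,
$$\sup_{B_0}|h|\le Ce^{-c\mu}\|h\|_k\qquad(h\in\mathcal V). \tag{16}$$
In particular, nonzero elements of $\mathcal V$ have positive degree.

Put $f_i=c_k\sigma_i/\sigma_\infty$, with $c_k$ chosen so that $f_0(o)=1$. The function $f_0$ has no zeros in $U_k$. By Lemma 12 and Hurwitz's theorem,
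$$f_i=z_if_0\in\mathcal V\quad(1\le i\le n),\qquad c\le|f_0|\le C\ \text{ on }\{|z|\le\tfrac12\}. \tag{17}$$

### 6.2. No cancellation

The functions $f_i$ depend on $k$. The next proposition lets us replace them by fixed functions.

**Proposition 13.** *There is a basis $e_1,\dots,e_\nu$ of $\mathcal V$ such that, uniformly in the coefficients,*
$$\max_j|c_j|\,\|e_j\|_k\le e^{o(\mu)}\Big\|\sum c_je_j\Big\|_k .$$

*Proof when $\lambda$ is bounded.* In this case $\mu\le C\log t$, and $\{|z|\le1/2\}$ lies between two $g$-balls of radii comparable to $\sqrt t$. By (T2), the elements of $\mathcal V$ have polynomial growth and a uniform doubling bound. So $\|\cdot\|_k$ is uniformly equivalent to $|\cdot|_{\sqrt t}$, where $|h|_R=\sup_{B(o,R)}|h|$.

Take a basis adapted to the filtration by order of growth. Let $d''<d'$ be consecutive orders. Split $h=h'+h''$, where $h'$ collects the basis terms of order at least $d'$. Fix $d\in(d'',d')$. By (T2) and compactness of the unit sphere, for all large $R$,
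$$|h'|_{2R}\ge2^d|h'|_R,\qquad|h''|_{2R}\le2^{d''}|h''|_R,\qquad|h|_{2R}\le C|h|_R .$$
Hence $|h'|_R\le C|h|_R$. So the component of $h$ of each order is controlled by $|h|_R$. On the span of the basis vectors of one order $d'$, the norm $|\cdot|_R$ is $R^{d'+o(1)}$ times a fixed norm. This proves the claim.

*Proof when $\lambda\to\infty$.* Now $\log t=o(\mu)$, so (14) gives
$$\operatorname{Vol}_g(U_k)\le e^{o(\mu)}. \tag{18}$$
Take a basis adapted to $\deg$. Thus $\deg\sum c_je_j=\max_{c_j\ne0}\deg e_j$ for *fixed* coefficients. The issue is that the coefficients may depend on $k$.

*Step 1: an affine model.* Choose generators of $\mathbb K$ in $\mathcal R$, including the $F_i$. Invert a suitable polynomial $h$ in them. This gives a smooth closed affine variety $X$ with function field $\mathbb K$, on which the $e_j$ and $1/(\sigma_*\Theta)$ are regular, and on which $1/h$ is one of the coordinates. The natural map $\iota:M\setminus\{h=0\}\to X$ is a local biholomorphism. We claim that, for some $c_0>0$,
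$$X_k:=\{x\in X:|x|\le e^{c_0\mu}\}\subset\iota(U_k\setminus\{h=0\}). \tag{19}$$

By (16), the coefficients of $f_1,\dots,f_n$ in the basis $e_j$ are $O(e^{-c\mu})$. So for small $c_0$ these functions tend to $0$ uniformly on $X_k$. The set $X_k$ is path connected for large $k$, because $|x|^2$ has finitely many critical values on $X$.

Lift a path in $X_k$, starting at a fixed point of $B_0\setminus\{h=0\}$. The lift stays away from $\{h=0\}$. By (17) it cannot reach $\{|z|=1/2\}$. So the whole path lifts, which proves (19).

*Step 2: an algebraic lower bound for the volume form.* Fix a large integer $p$. Let $s_a$ be an orthonormal basis of the holomorphic sections of $K_M^{-p}$ for the norm
$$\int|s|_g^2\,(1+|F|^2)^{-2n}dV_g .$$
The basis is finite, and the $s_a$ are rational, because the $s_a\Theta^p$ lie in one $\mathcal R_l$.

Apply the Ohsawa–Takegoshi–Manivel theorem [D2, Theorem 4.1] to a regular fibre of $F$. If $x$ lies on this fibre, we get a section with $|s(x)|_g=1$ and squared norm at most $C|\Theta(x)|^{-2}$. Hence $\sum|s_a|_g^2\ge c|\Theta|_g^2$. If $\eta$ is a local frame of $K_M$ and $dV_g=J\,|\eta\wedge\bar\eta|$, this reads
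$$J^{p+1}\ge c\,\frac{|\Theta/\eta|^2}{\sum|s_a\eta^p|^2}. \tag{20}$$

*Step 3: logarithmic coordinates.* By Hironaka's theorem, choose a smooth projective model $\bar X$ with a simple normal crossing divisor whose complement is an open subset of $X$. We require this divisor to contain the zeros and poles of the coordinates of $X$, the $e_j$, the form $\Theta$ and the $s_a$.

Let $Z\subset\bar X$ be the centre of $-\deg$, and let $\mathcal O$ be the local ring of $\bar X$ along $Z$. Units of $\mathcal O$ have degree $0$, and elements of its maximal ideal have negative degree.

Choose regular parameters $w_1,\dots,w_q$ of $\mathcal O$ that include equations of the divisor components containing $Z$. Choose units $w_{q+1},\dots,w_n$ that restrict to a transcendence basis on $Z$. Put
$$\eta=d\log w_1\wedge\dots\wedge d\log w_n .$$
The coordinates of $X$, the $e_j$, $\Theta/\eta$ and the $s_a\eta^p$ are Laurent monomials in $w_1,\dots,w_q$ times units. We claim that
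$$\beta:=\deg(\Theta/\eta)-\max_a\deg(s_a\eta^p)\le0. \tag{21}$$

In a fixed coordinate neighbourhood of a general point of $Z$, consider the region
$$1\le|w_i|\,e^{-\epsilon_0\mu\deg w_i}\le2\qquad(1\le i\le q).$$
Its volume for $|\eta\wedge\bar\eta|$ is a positive constant. On it, each of the functions just listed has size comparable to $e^{\epsilon_0\mu\deg}$. For small $\epsilon_0>0$ the region therefore lies in $X_k$. By (18), (19) and (20),
$$e^{o(\mu)}\ge c\exp\big(2\epsilon_0\beta\mu/(p+1)\big).$$
This proves (21).

Write $\eta=\eta_k\,dz$, where $dz=dz_1\wedge\dots\wedge dz_n$, and evaluate at a generic point $z_*$ as in (15). The sequence $\Theta/dz$ has bounded degree and is bounded below at $o$. So $|\Theta/dz|\ge c$ at $z_*$, by Lemma 12.

Since $g(t)\le g$, the mean value inequality in the chart gives $|s_a\,dz^p|\le C_pe^{C_1\mu}$. Here $C_1$ depends only on $n$ and the $\deg F_i$, and not on $p$. Now (15) and (21) give
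$$|\eta_k(z_*)|\ge e^{-\epsilon\mu},\qquad\epsilon=\frac{C_1+1}{p+1}.$$

The matrix $\partial\log w/\partial z$ is holomorphic and bounded near $z_*$, and its determinant is $\eta_k$. Put $D_i=w_i\,\partial/\partial w_i$. Cauchy's estimates give
$$|D^\alpha f(z_*)|\le Ce^{2\nu\epsilon\mu}\|f\|_k\qquad(f\in\mathcal V,\ |\alpha|<\nu). \tag{22}$$

*Step 4: a Wronskian.* Write $e_j=w^{m_j}u_j$, with $w^{m_j}$ a Laurent monomial in $w_1,\dots,w_q$ and $u_j$ a unit. Put $\bar e_j=w^{m_j}u_j|_Z$, regarding $u_j|_Z$ locally as a function of $w_{q+1},\dots,w_n$.

The $\bar e_j$ are linearly independent. Otherwise a relation would hold among terms with the same exponent $m_j$. The corresponding combination of the $e_j$ would have smaller degree, contrary to the choice of basis.

By the generalized Wronskian criterion, there are multi-indices $\alpha_1,\dots,\alpha_\nu$ of length less than $\nu$ with $\det(D^{\alpha_i}\bar e_j)\not\equiv0$. The matrix $(D^{\alpha_i}e_j/e_j)$ has entries in $\mathcal O$, and its residue is $(D^{\alpha_i}\bar e_j/\bar e_j)$. So it is invertible over $\mathcal O$. By (15), for generic $z_*$ its inverse has size at most $e^{o(\mu)}$ at $z_*$.

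For $f=\sum c_je_j$ we have $D^{\alpha_i}f=\sum_j(D^{\alpha_i}e_j/e_j)\,c_je_j$. Invert this system and use (15) and (22):
$$|c_j|\,\|e_j\|_k\le e^{(2\nu\epsilon+o(1))\mu}\|f\|_k .$$
The basis and $\nu$ do not depend on $p$, and $\epsilon\to0$ as $p\to\infty$. ∎

### 6.3. Proof of Proposition 9

By (17), the functions $f_1,\dots,f_n$ have bounded norms and have Jacobian $1$ at $z=0$. Expand them in the basis $e_j$. By Proposition 13 and multilinearity, there are $n$ basis elements $x_1,\dots,x_n$ such that the map
$$z\longmapsto\big(x_1/\|x_1\|_k,\dots,x_n/\|x_n\|_k\big)$$
has Jacobian of modulus at least $e^{-o(\mu)}$ at $0$. There are finitely many choices, so along the ultrafilter $x=(x_1,\dots,x_n)$ is independent of $k$. Put $d_i=\deg x_i>0$.

By the quantitative inverse function theorem, the germ of $x^{-1}$ at $0$ extends to a polydisc $\mathcal D_k$ with radii $e^{(d_i-o(1))\mu}$. We may arrange that its values lie in any prescribed small ball $\{|z|\le\epsilon_1\}$.

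These polydiscs exhaust $\mathbb C^n$. So the germ extends to a holomorphic map $\Psi:\mathbb C^n\to M$. The identities $x\circ\Psi=\mathrm{id}$ and $\Psi\circ x=\mathrm{id}$ hold near the base points, hence everywhere. **Thus $x$ is a biholomorphism.**

Let $\kappa\in\mathcal I$. It preserves $g(t)$, and $d_t(o,\kappa o)\to0$. So for small $\epsilon_1$ it maps $\{|z|\le\epsilon_1\}$ into $\{|z|\le1/2\}$. Hence
$$|x_i\circ\kappa\circ\Psi|\le e^{(d_i+o(1))\mu}\quad\text{on }\mathcal D_k .$$
By Cauchy's estimates, $x_i\circ\kappa$ is a polynomial in $x$ of weighted degree at most $d_i$, where $x_j$ has weight $d_j$.

So $\mathcal I$ preserves each finite-dimensional space $\mathcal P_d$ of polynomials of weighted degree at most $d$. It also preserves the subspace $\mathcal P'_d$ spanned by the polynomials of smaller degree and the products $\mathcal P_{d'}\mathcal P_{d''}$ with $d',d''>0$ and $d'+d''\le d$. The quotient $\mathcal P_d/\mathcal P'_d$ has as a basis the $x_i$ with $d_i=d$.

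Since $\mathcal I$ is compact, we can choose an invariant complement to $\mathcal P'_d$ for each weight $d$ that occurs. Bases of these complements form new coordinates, related to $x$ by a block triangular polynomial automorphism. In them $\mathcal I$ acts linearly, and after a linear change it acts unitarily. ∎

## 7. Proofs of the main results

Write the de Rham decomposition as
$$\widetilde M=Y'\times\mathbb C^l\times M_1\times\dots\times M_s,$$
where $Y'$ is compact, $\mathbb C^l$ is flat, and each $M_i$ satisfies (H). A holomorphic isometry acts separately on $Y'$, on $\mathbb C^l$ and on $\prod M_i$. On the last product it permutes holomorphically isometric factors.

*Proof of Theorem A.* By [M], $Y'$ is biholomorphic to a Hermitian symmetric space $Y$ of compact type. Its holomorphic isometry group is compact. It is therefore conjugate in $\operatorname{Aut}(Y)$ into the maximal compact subgroup preserving the symmetric Kähler–Einstein metric. Apply Proposition 9 to each $M_i$, using the same coordinates on holomorphically isometric factors. ∎

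*Proof of Theorem B.* Take the product of the flow on $Y'$, which preserves BK ≥ 0 by [M], the static flow on $\mathbb C^l$, and the flows of Proposition 6. Use the same flow on holomorphically isometric factors. By uniqueness on $Y'$ and Proposition 6(b), the product flow descends to $M$. ∎

*Proof of the Corollary.* Part 1 is Theorem A applied to the deck group.

The resulting locally symmetric metric has nonnegative sectional curvature. Part 2 then follows from the soul theorem and the convex exhaustion of Cheeger–Gromoll [CG], since convex functions on a Kähler manifold are psh.

If Ric > 0 at a point, then $l=0$. The deck group acts linearly on $\mathbb C^m$, so it preserves $Y\times\{0\}$. Every automorphism of $Y$ has a fixed point, by the holomorphic Lefschetz formula. Hence the deck group is trivial. If $M$ is noncompact and BK > 0 at a point, then $M$ is also irreducible, so $Y$ is a point. ∎
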